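# The motivic Segal conjecture and abelian Sylow subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group, and let $k$ be a perfect field containing a primitive $\exp(G)$-th root of unity. We prove that the motivic Segal conjecture holds for $G$ over $k$ if and only if every Sylow subgroup of $G$ is abelian. The conjecture was previously known for $\mu_\ell$ with $\ell$ prime. For the dihedral and quaternion groups of order 8, we show that it can fail already in bidegree $(0,0)$.

## 1. Introduction

Throughout, $k$ is a perfect field and $G$ is a finite group whose order is invertible in $k$. Let $\mathrm{SH}^G(k)$ be the stable equivariant motivic category, with unit $\mathbb S_G$. We use the equivariant Nisnevich topology, as is now standard. Herrmann [He] showed that equivariant K-theory fails descent for the finer fixed-point topology.

Let $EG\to BG$ be the geometric universal torsor of Morel–Voevodsky and Totaro. Let $I$ be the augmentation ideal of the Burnside ring $A(G)$, and let $\eta$ be the Hopf map. The projection $EG_+\to S^0$ induces the *Segal map*
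$$\sigma_G:(\mathbb S_G)^\wedge_{I,\eta}\longrightarrow F\big(EG_+,(\mathbb S_G)^\wedge_\eta\big).$$
Write $\sigma_{G,p}$ for its $p$-completion. By the tom Dieck splitting of Gepner–Heller [GH], $\sigma_G$ gives on $G$-fixed points a map of motivic spectra
$$\Big(\bigoplus_{(K)\le G}\Sigma^\infty_+B(N_GK/K)\Big)^\wedge_{I,\eta}\longrightarrow F(BG_+,\mathbb S^\wedge_\eta).\tag{1}$$
The *motivic Segal conjecture* for $G$ is the statement that (1) is an equivalence.

**Previous results.** In topology, the conjecture holds for every finite group. This is Carlsson's theorem [Ca], which builds on work of Lin, Gunawardena and Adams–Gunawardena–Miller [AGM]. Motivically, Gregersen and Rognes [GR] proved the conjecture for $\mu_\ell$ with $\ell$ prime, after $(\ell,\eta)$-completion and over more general bases than fields. To my knowledge, it had not been decided for any $p$-group of order greater than $p$.

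**Theorem A.** *Suppose that $k$ contains a primitive $\exp(G)$-th root of unity. The following are equivalent.*

1. *$\sigma_G$ is an equivalence in $\mathrm{SH}^G(k)$.*
2. *The map (1) is an equivalence in $\mathrm{SH}(k)$.*
3. *Every Sylow subgroup of $G$ is abelian.*

The first condition also identifies the cohomotopy of the Borel construction of every smooth $G$-scheme with its completed equivariant cohomotopy. Theorem A follows from a statement at one prime.

**Theorem B.** *Let $p$ divide $|G|$, and let $P$ be a Sylow $p$-subgroup.*

1. *If $P$ is abelian and $\mu_{\exp(P)}\subset k(\mu_p)$, then $\sigma_{G,p}$ is an equivalence in $\mathrm{SH}^G(k)$.*
2. *If $P$ is nonabelian, then $\sigma_{G,p}$ does not induce an equivalence on $G$-fixed point spectra.*

The condition on roots of unity is automatic when $P$ is elementary abelian, and part 2 needs no such condition. The case left undecided is that of an abelian $P$ over a field with too few roots of unity, such as $\mathbb Z/4$ over $\mathbb R$.

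The failure cannot be repaired by changing the map, or by restricting to Segal's original degree.

**Theorem C.**

1. *Let $k=\mathbb C$, and suppose $G$ has a nonabelian Sylow $p$-subgroup. There is a class $y\in\pi_{0,1}F(BG_+,\mathbb S^\wedge_{p,\eta})$ all of whose powers have infinite order. In particular, this spectrum is not the completion of any bounded below motivic spectrum.*
2. *Let $G$ be dihedral or quaternion of order 8. Then $\sigma_{G,2}$ is not surjective on $\pi^G_{3,3}$ over $\mathbb C$, and it is not surjective on $\pi^G_{0,0}$ over $\mathbb C(t_1,t_2,t_3)$.*

For abelian groups we complete at one character at a time. Each step reduces to a residue calculation over the Steenrod algebra (§§3–5). For nonabelian groups we use the class $\dim V-\chi(\mathbb P(V))$ of a representation $V$. In the cohomotopy of $BG$ this class comes from $BGL_n$, which forces a power of it to be divisible by the Bott element $\tau$. Geometric fixed points rule out such divisibility in the equivariant sphere (§6).

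## 2. Conventions and results used

We write $S^{a,b}=S^{a-b}\wedge\mathbb G_m^{\wedge b}$ and $T^V=V/(V\setminus0)$. Objects of $\mathrm{SH}(k)$ are given the trivial action when needed. Once $p$ is fixed, $E^\wedge$ means $E^\wedge_{p,\eta}$, and $H$ is the mod $p$ motivic cohomology spectrum.

"Bounded below" refers to the homotopy $t$-structure. By Morel [Mo], a $c$-connective spectrum has $\pi_{a,b}=0$ for $a-b<c$, and $\pi_{-n,-n}\mathbb S=K_n^{MW}(k)$. In particular, every element of rank zero in $\pi_{0,0}\mathbb S=GW(k)$ is a multiple of $\eta$.

We use the following results.

**(R1)** [Ho1, KR; GH, §3]. The category $\mathrm{SH}^G(X)$ depends only on the stack $[X/G]$, and it satisfies Nisnevich descent and continuity. Smooth representable pullback preserves limits and internal Homs. Smooth projective $G$-schemes are dualizable. As a motivic space, $EG$ is the sieve of objects with trivial stabilizers.

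**(R2)** [Ba, Proposition 1.3]. For abelian $G$, the category $\mathrm{SH}^G(k)$ is generated by the objects $\Sigma^{a,b}\Sigma^\infty_+Y$, where $Y$ is smooth, some subgroup $K$ acts trivially on $Y$, and $G/K$ acts freely.

**(R3)** [GH, §§4–6]. The geometric fixed point functors $\Phi^K$ are symmetric monoidal left adjoints, and $\Phi^K\Sigma^\infty_+Y=\Sigma^\infty_+Y^K$. For $C$ of prime order, the Adams isomorphism $E_{hC}:=(EC_+\wedge E)/C\simeq(EC_+\wedge E)^C$ gives a natural cofibre sequence
$$E_{hC}\to E^C\to\Phi^CE.$$
For $E\in\mathrm{SH}(k)$, the composite $E\to E^C\to\Phi^CE$ is an equivalence.

**(R4)** [GH, Theorem 7.4]. For $G$ abelian and $N\le G$, there is an equivalence
$$(\mathbb S_G)^N\simeq\bigoplus_{K\le N}\Sigma^\infty_+B(G/K,N/K)\quad\text{in }\mathrm{SH}^{G/N}(k).$$
Here $B(G,N)=\operatorname{colim}_mU_m/N$, where $U_m$ is the locus on which $N$ acts freely in $m$ copies of the regular representation of $G$.

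**(R5)** [Ma; BØ, Theorem 2.3]. For $E\in\mathrm{SH}(k)$ bounded below,
$$E^\wedge_{p,\eta}\simeq\operatorname{Tot}(H^{\wedge\bullet+1}\wedge E),\qquad E^\wedge_\eta\simeq\operatorname{Tot}(MGL^{\wedge\bullet+1}\wedge E).$$

### Euler characteristics and completions

For a smooth projective $G$-scheme $X$, let $\chi(X)\in\pi^G_{0,0}\mathbb S_G$ be the trace of the identity of $\Sigma^\infty_+X$. On finite $G$-sets this defines the action of $A(G)$. By the definition of the trace,
$$X_+\wedge E=0\quad\Longrightarrow\quad\chi(X)\text{ acts as zero on }E.\tag{2}$$

An object $E$ is $\alpha$-complete if $F(\mathbb S_G[\alpha^{-1}],E)=0$. Complete objects are closed under limits and under $F(Y,-)$. An $\alpha$-complete object on which $\alpha$ is invertible is zero. Completion commutes with limits, internal Homs and fixed points.

**Lemma 2.1.** *If $E$ is $\eta$-complete, then $F(EG_+,E)$ is $I$-complete.*

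*Proof.* Let $\alpha\in I$. It suffices to show that $(\mathbb S_G/\eta)[\alpha^{-1}]$ vanishes in $\mathrm{SH}^G(U)=\mathrm{SH}(U/G)$ for every smooth $U$ with free action. This can be checked at the residue fields of $U/G$ [BH, Proposition B.3]. There $\alpha$ has rank zero, so it is a multiple of $\eta$. ∎

Thus $\sigma_G$ is defined. Its fibre is $F(\widetilde EG,(\mathbb S_G)^\wedge_{I,\eta})$, where $\widetilde EG$ is the cofibre of $EG_+\to S^0$.

Let $P\le G$ be a $p$-subgroup, and let $\Xi$ be the right adjoint of $\Phi^P:\mathrm{SH}^G(k)\to\mathrm{SH}(k)$. Since $|X^P|\equiv|X|\pmod p$ for finite $G$-sets $X$, the functor $\Phi^P$ sends $I$ into $p\mathbb Z$. So $\Xi$ sends $(p,\eta)$-complete objects to $(I,p,\eta)$-complete objects. Consequently, for a finite spectrum $Q\in\mathrm{SH}(k)$, the map given by $\Phi^P$ extends over the completion to a *mark homomorphism*
$$\varphi_P:\pi^G_{a,b}\big((\mathbb S_G)^\wedge_{I,p,\eta}\wedge Q\big)\to\pi_{a,b}(Q^\wedge).\tag{3}$$

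## 3. A residue theorem

This section is algebraic. It adapts the analysis of the Singer construction in [AGM] (see also [GR]) and the Galois descent idea of Priddy–Wilkerson [PW]. For odd $p$, the result is essentially contained in those papers. At $p=2$ our algebra is not the classical Steenrod algebra, so we give a full proof, valid at all primes.

Vector spaces are bigraded over $\mathbb F_p$, with Koszul signs determined by the first degree. Duals $(-)^\vee$ are taken degreewise. Coordinate rings are graded commutative, and their odd elements square to zero. We describe maps between them by their effect on points.

Let $\mathsf G$ be the group of pairs $g=(g_0,g_1)$ of series
$$g_0(t)=t+\sum_{i\ge1}\xi_it^{p^i},\qquad g_1(t)=\sum_{i\ge0}\tau_it^{p^i},$$
with product $gh=(h_0\circ g_0,\ g_1+h_1\circ g_0)$. The degrees are $|\xi_i|=-(2p^i-2,p^i-1)$ and $|\tau_i|=-(2p^i-1,p^i-1)$. Thus $\mathcal O(\mathsf G)=\mathbb F_p[\xi_i]\otimes\Lambda(\tau_i)$ with Milnor's coproduct. Put $\bar{\mathcal A}=\mathcal O(\mathsf G)^\vee$.

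Let $\mathsf G_n\subset\mathsf G$ be the subgroup defined by
$$\xi_i^{p^{n+1-i}}=0\quad(1\le i\le n),\qquad \xi_i=\tau_i=0\quad(i>n).\tag{4}$$
The algebra $\mathcal A(n)=\mathcal O(\mathsf G_n)^\vee$ has dimension $d_n=2^{n+1}p^{n(n+1)/2}$, and $\bar{\mathcal A}=\bigcup\mathcal A(n)$. A *Tor-equivalence* is a map of left $\bar{\mathcal A}$-modules, possibly of nonzero degree, inducing an isomorphism on $\operatorname{Tor}^{\bar{\mathcal A}}_*(\mathbb F_p,-)$.

Fix $\epsilon_1,\dots,\epsilon_r\in\{0,1\}$, and put
$$\mathcal O(\mathsf X)=\mathbb F_p[x^{\pm1}]\otimes\Lambda(u),\qquad M=\mathcal O(\mathsf Z)=\mathbb F_p[y_1,\dots,y_r]\otimes\Lambda(v_1,\dots,v_r).$$
Here $x,y_i$ have degree $(2,1)$, and $u,v_i$ have degree $(1,1)$. The formulas
$$(x,u)g=(g_0(x),\,u+g_1(x)),\qquad (y_i,v_i)g=(g_0(y_i),\,v_i+\epsilon_ig_1(y_i))$$
define right actions of each $\mathsf G_n$. They make both rings left $\bar{\mathcal A}$-modules. The formulas also make sense for any $g$ whose components are polynomials, although $g_0(x)$ need not then be invertible.

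The group $\Gamma=\mathbb F_p^r$ acts on $\mathsf X\times\mathsf Z$ by
$$(y_i,v_i)\mapsto(y_i+\gamma_ix,\ v_i+\epsilon_i\gamma_iu).$$
This commutes with the actions of the $\mathsf G_n$, because $g_0$ and $g_1$ are additive.

Let $\operatorname{Res}:\mathcal O(\mathsf X)\to\mathbb F_p$ extract the coefficient of $ux^{-1}$. It is $\mathsf G_n$-invariant. Indeed $g_0'=1$, so the coefficient of $x^{-1}$ in $g_0(x)^j$ is the residue of $g_0^j\,dg_0$, which is $\delta_{j,-1}$. We also write $\operatorname{Res}$ for the induced $\bar{\mathcal A}$-linear map $\mathcal O(\mathsf X\times\mathsf Z)\to M$.

**Proposition 3.1.** *The map*
$$\mathcal O(\mathsf X\times\mathsf Z)\to\bigoplus_{\gamma\in\Gamma}M,\qquad F\mapsto(\operatorname{Res}\gamma^*F)_\gamma,$$
*is a Tor-equivalence.*

*Proof.* For $s=(x,u)\in\mathsf X$, put
$$f_s=(t-x^{1-p}t^p,\ -ux^{-1}t)\in\mathsf G,$$
so that $sf_s=(0,0)$. For $n\ge1$, let $\mathsf Y_n$ consist of the pairs $(s,h)\in\mathsf X\times\mathsf G$ such that $h$ satisfies all the equations (4) except the one for $\xi_1$, and $sh=(0,0)$.

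*Step 1. The map $\mathsf X\times\mathsf G_{n-1}\to\mathsf Y_n$, $(s,g)\mapsto(s,f_sg)$, is an isomorphism.*

Write $f=f_s$ and $a=-x^{1-p}$. Since $a$ is a unit, an additive polynomial $q$ of degree at most $p^n$ is uniquely of the form $\tilde q\circ f_0+ct$, with $\tilde q$ additive of degree at most $p^{n-1}$. Moreover, $c=0$ exactly when $q(x)=0$.

Apply this to $h_0$ and $h_1-f_1$. We find that $sh=0$ exactly when $h=f_sg$ for a unique $g$ with $\xi_i(g)=\tau_i(g)=0$ for $i\ge n$. In that case
$$\xi_i(h)=\xi_i(g)+a^{p^{i-1}}\xi_{i-1}(g).$$
By descending induction on $i$, the remaining equations on $h$ are equivalent to $g\in\mathsf G_{n-1}$.

*Step 2. Let $\mathsf G_n$ act on $\mathsf Y_n$ by $g(s,h)=(sg^{-1},gh)$. Then $\mathcal O(\mathsf Y_n)$ is a retract of a cofree comodule, and its ring of invariants is $R_n=\mathbb F_p[x^{\pm p^n}]$.*

With $\xi_0=1$, we have
$$\xi_l(gh)=\sum_{i+j=l}\xi_i(h)\xi_j(g)^{p^i},\qquad \tau_l(gh)=\tau_l(g)+\sum_{i+j=l}\tau_i(h)\xi_j(g)^{p^i}.$$
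These formulas and (4) show that the action preserves $\mathsf Y_n$. The element $x^{p^n}$ is invariant, again by (4).

By Step 1, $\mathcal O(\mathsf Y_n)$ is free over $R_n$ of rank $2p^nd_{n-1}=d_n$, on a basis containing 1. The map $(g,w)\mapsto(gw,w)$ induces
$$\mathcal O(\mathsf Y_n)\otimes_{R_n}\mathcal O(\mathsf Y_n)\to\mathcal O(\mathsf G_n)\otimes\mathcal O(\mathsf Y_n).$$
This is surjective because $g=(gh)h^{-1}$. Both sides are free of rank $d_n^2$ over $R_n$, so it is an isomorphism. It is equivariant for the actions on the first factors. The left side is a sum of shifted copies of $\mathcal O(\mathsf Y_n)$, which proves the first assertion. Taking invariants gives
$$\mathcal O(\mathsf Y_n)^{\mathsf G_n}\otimes_{R_n}\mathcal O(\mathsf Y_n)=\mathcal O(\mathsf Y_n),$$
which proves the second.

*Step 3. The map $\operatorname{Res}:\mathcal O(\mathsf X\times\mathsf Z)^\Gamma\to M$ is a Tor-equivalence.*

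Put $\mathcal D_n=\mathcal O(\mathsf Y_n)^\vee$. The action of Step 2 and the right action $(s,h)g=(s,hg)$ make it an $(\mathcal A(n),\mathcal A(n-1))$-bimodule. The inclusions $\mathsf Y_n\subset\mathsf Y_{n+1}$ give an $\bar{\mathcal A}$-bimodule $\mathcal D=\operatorname{colim}\mathcal D_n$. The projection $(s,h)\mapsto h$ gives a bimodule map $\pi:\mathcal D\to\bar{\mathcal A}$.

By Step 1, $\mathcal D=\mathcal O(\mathsf X)^\vee\otimes\bar{\mathcal A}$ is free as a right module. By Step 2, $\mathcal D_n$ is projective over $\mathcal A(n)$, with coinvariants $R_n^\vee$. Hence
$$\operatorname{Tor}_*^{\bar{\mathcal A}}(\mathbb F_p,\mathcal D)=\operatorname{colim}R_n^\vee=\mathbb F_p,$$
concentrated in homological degree zero and detected by evaluation at 1. So $\pi$ is a Tor-equivalence. Since $\mathcal D$ is right free, $\pi\otimes1:\mathcal D\otimes_{\bar{\mathcal A}}M\to M$ is also a Tor-equivalence.

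It remains to identify this map. Define
$$\Theta:\mathcal D_n\otimes M\to\mathcal O(\mathsf X)^\vee\otimes M$$
by letting $\Theta(d\otimes m)$ send $\phi\in\mathcal O(\mathsf X)$ to $\langle d,\ m(zh)\phi(s)\rangle$. The pairing is in the variables $(s,h)$, and the result is a function of $z\in\mathsf Z$.

The identity $z(hg)=(zh)g$ shows that $\Theta$ is balanced over $\mathcal A(n-1)$. The left action of $g$ changes the integrand to $m((zg)h)\phi(sg^{-1})$. So $\Theta$ is $\mathcal A(n)$-linear for the diagonal action on its target. It is compatible with increasing $n$, and evaluation at $\phi=1$ recovers $\pi\otimes1$.

The perfect invariant pairing $\operatorname{Res}(\phi\psi)$ identifies $\mathcal O(\mathsf X)^\vee$ with a shift of $\mathcal O(\mathsf X)$, and it identifies evaluation at 1 with $\operatorname{Res}$. As a vector space, $\mathcal D\otimes_{\bar{\mathcal A}}M=\mathcal O(\mathsf X)^\vee\otimes M$. In these terms $\Theta$ is the substitution $F(s,z)\mapsto F(s,zf_s)$. It is therefore injective, and its image is the $\mathcal O(\mathsf X)$-algebra generated by the $\Gamma$-invariant elements
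$$y_i-x^{1-p}y_i^p,\qquad v_i-\epsilon_iuy_i/x.$$

Over this subalgebra, $\mathcal O(\mathsf X\times\mathsf Z)$ is free on the monomials $\prod(y_i/x)^{j_i}$ with $0\le j_i<p$. These monomials span the regular representation of $\Gamma$. So the image of $\Theta$ is exactly the ring of invariants, which proves Step 3. We also see that $\mathcal O(\mathsf X\times\mathsf Z)$ is free over $\mathbb F_p[\Gamma]$.

*Step 4. Descent.*

The map in the proposition is an equivariant map of free $\mathbb F_p[\Gamma]$-modules. For such modules, the norm identifies derived coinvariants with invariants. Let $K$ be the bar complex computing Tor of the cone of this map. By Step 3, $\mathbb F_p\otimes^L_{\mathbb F_p[\Gamma]}K=0$.

If $K$ were not acyclic, its lowest nonzero homology group would have zero coinvariants. This is impossible, because the augmentation ideal of $\mathbb F_p[\Gamma]$ is nilpotent. ∎

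## 4. From Tor-equivalences to equivalences

Call $E\in\mathrm{SH}(k)$ *split* if it is bounded below and there is an equivalence of $H$-modules
$$H\wedge E\simeq\bigoplus_\alpha\Sigma^{a_\alpha,b_\alpha}H,$$
where for each $c$ only finitely many $\alpha$ have $b_\alpha\le c$ or $a_\alpha-b_\alpha\le c$. This sum is also a product, since $H^{a,b}(U)=0$ for smooth $U$ and $a>b+\dim U$. The cohomology of a split spectrum is free over $H^{**}=H^{**}(k)$. Split spectra are closed under smash products and satisfy the Künneth formula.

Let $\mathcal A=H^{**}(H)$ be the motivic Steenrod algebra, and let $H^+\subset H^{**}$ be the ideal of positive weight. We use the following facts from [V1, HKØ].

- The spectrum $H$ is split.
- The algebra $\mathcal A$ lies in nonnegative weights, and its weight zero part is $\Lambda(\beta)$.
- The ideal $H^+\mathcal A$ is two-sided, and $\mathcal A/H^+\mathcal A=\bar{\mathcal A}$. This includes $p=2$, since the relation for $\tau_i^2$ has coefficients in $H^+$.

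Write $\bar H(E)=H^{**}(E)/H^+H^{**}(E)$. This is an $\bar{\mathcal A}$-module.

**Lemma 4.1.** *Let $Y\to\{E_n\}$ be a map from a split spectrum to a tower of split spectra. Suppose the $H^{**}(E_n)$ have $H^{**}$-bases for which the transition maps are inclusions of bases. If $\operatorname{colim}\bar H(E_n)\to\bar H(Y)$ is a Tor-equivalence, then $Y^\wedge\to\lim E_n^\wedge$ is an equivalence in $\mathrm{SH}(k)$.*

*Proof.* Fix a smooth $k$-scheme $U$, and put $W=H^{**}(U)$.

For split $E$, the spectrum $H^{\wedge s+1}\wedge E$ is both a sum and a product of suspensions of $H$. So its cohomology $P_s(E)$ is a free $\mathcal A$-module, and
$$[\Sigma^{*,*}U_+,H^{\wedge s+1}\wedge E]=\operatorname{Hom}_{\mathcal A}(P_s(E),W).$$
The complex $P_\bullet(E)$ resolves $H^{**}(E)$, because the augmented cosimplicial object splits after smashing with $H$.

The maps $P_s(E_n)\to P_s(E_{n+1})$ are inclusions of bases. Their colimit is therefore free, and no $\lim^1$ terms arise when we take the limit over $n$. By (R5), we get a map of conditionally convergent spectral sequences
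$$\begin{aligned}
\operatorname{Ext}_{\mathcal A}(H^{**}Y,W)&\Longrightarrow[\Sigma^{*,*}U_+,Y^\wedge],\\
\operatorname{Ext}_{\mathcal A}(\operatorname{colim}H^{**}E_n,W)&\Longrightarrow[\Sigma^{*,*}U_+,\lim E_n^\wedge].
\end{aligned}$$
By the comparison theorem [Bo, Theorem 7.2], it suffices to prove that this map is an isomorphism on $E_2$.

Let $K$ be the cone of $\operatorname{colim}H^{**}E_n\to H^{**}Y$. Both modules, and $\mathcal A$ itself, are free over $H^{**}$. So reducing $\mathcal A$-free resolutions modulo $H^+$ gives $\bar{\mathcal A}$-free resolutions. The hypothesis therefore says that $\mathbb F_p\otimes^L_{\mathcal A}K=0$. Hence $R\operatorname{Hom}_{\mathcal A}(K,V)=0$ whenever $\mathcal A$ acts on $V$ through $\mathbb F_p$.

The module $W$ lies in nonnegative weights. Each quotient $W/W^{\text{weight}\ge j}$ has a finite filtration with subquotients of this kind: filter by weight, and then by $\ker\beta$. Finally, $W$ is the limit of the surjective tower of these quotients. So $R\operatorname{Hom}_{\mathcal A}(K,W)=0$. ∎

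### Classifying spaces

Let $N=\prod_{i=1}^r\mu_{q_i}$, where the $q_i>1$ are powers of $p$, and let $\psi_i$ be the coordinate characters. A character $\psi$ has a first Chern class $y_\psi\in H^{2,1}(BN)$. If $\psi^p=1$, it also has a torsor class $v_\psi\in H^{1,1}(BN)$, with sign chosen so that $\beta v_\psi=y_\psi$. Both classes are natural and additive in $\psi$.

The space $B\mu_q$ is the complement of the zero section in $\mathcal O(-q)$ over $\mathbb P^\infty$. The Euler class of this bundle vanishes mod $p$. As in [V1, §6], it follows that $\Sigma^\infty_+BN$ is split and that
$$\bar H(BN)=\mathbb F_p[y_1,\dots,y_r]\otimes\Lambda(v_1,\dots,v_r),\qquad y_i=y_{\psi_i},\quad v_i=v_{\psi_i^{q_i/p}}.$$
The Milnor coaction is $y_\psi\mapsto g_0(y_\psi)$ and $v_\psi\mapsto v_\psi+g_1(y_\psi)$. This follows by naturality from the cases of $B\mathbb G_m$ and $B\mu_p$ [V1, §12]. Thus
$$\bar H(BN)=\mathcal O(\mathsf Z),\qquad\text{with }\epsilon_i\equiv q_i/p\pmod p.\tag{5}$$

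## 5. Abelian Sylow subgroups

Until the last proof of this section, $G$ is an abelian $p$-group and $\mu_{\exp G}\subset k$.

Let $C=\mu_p\subset k^\times$, let $\lambda$ be its standard character, and let $L_n$ be the Thom spectrum of $-n\lambda$ over $BC$. It is split. By the Thom isomorphism, $H^{**}(L_n)$ has a basis of monomials $u^\delta x^j$ with $\delta\in\{0,1\}$ and $j\ge-n$.

For $Y\in\mathrm{SH}(k)$, the sequence (R3) for $T^{-n\lambda}\wedge Y$ has a boundary map
$$\partial_n:Y\to\Sigma L_n\wedge Y.$$
It is natural in $Y$ and compatible with the maps $L_{n+1}\to L_n$.

**Lemma 5.1.** *There are scalars $c_{a,b}\in\mathbb F_p^\times$ such that*
$$\partial_n^*(\phi\times m)=c_{a,b}\operatorname{Res}(\phi)\,m$$
*for every basis monomial $\phi$ and every $m\in H^{a,b}(Y)$.*

*Proof.* By naturality, we may take $m$ to be the tautological class of $Y=\Sigma^{a,b}H$. Then $\partial_n^*(\phi\times m)$ is a Steenrod operation of degree $|\phi|+(1,0)$ applied to $m$. Write $\phi=u^\delta x^j$.

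If $j\ge0$, the operation is zero, because $\partial_0=0$ by (R3). If $j+\delta<0$, the operation has negative weight and is again zero. The only remaining monomial is $ux^{-1}$. For it the operation has degree $(0,0)$, so it is a scalar $c_{a,b}$.

To see that $c_{a,b}\ne0$, take $Y=S^{a,b}$. Its boundary map is a suspension of the one for $\mathbb S$. So it suffices to show that $\partial_1:\mathbb S\to\Sigma L_1$ is nonzero in cohomology.

Suppose it is zero. Since $L_1$ is split, $H\wedge\partial_1=0$. So some $f\in H_{0,0}((T^{-\lambda})^C)$ maps to 1 on geometric fixed points. The canonical map $e:T^{-\lambda}\to\mathbb S_C$ is an equivalence on geometric fixed points and is null after forgetting the action. Hence $1-e_*f\in H_{0,0}(\mathbb S_C^C)$ comes from $H_{0,0}(BC)$, and its underlying class is 1.

On the other hand, consider the composite $\Sigma^\infty_+BC\to\mathbb S_C^C\to\mathbb S$, where the second map forgets the action. On the base point it is
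$$\mathbb S\simeq(\Sigma^\infty_+C)^C\to\bigoplus_C\mathbb S\to\mathbb S.$$
The $p$ components of the middle map agree, so this map is divisible by $p$. The composite therefore represents zero in $H^{0,0}(BC)=\mathbb F_p$, and it induces zero in homology. This is a contradiction. ∎

**Proposition 5.2.** *For every surjection $\lambda:G\to C$, we have $\lim_n\big((T^{-n\lambda})^G\big)^\wedge=0$.*

*Proof.* Let $N=\ker\lambda$. The spectrum $T^{-n\lambda}$ is invertible and inflated from $C$. So (R4) gives, naturally in $n$,
$$(T^{-n\lambda})^G\simeq\bigoplus_{K\le N}\big(T^{-n\lambda}\wedge B(G/K,N/K)_+\big)^C.$$
After replacing $G$ by $G/K$, it suffices to treat the summand with $B=B(G,N)$.

The Borel construction $(B\times EC)/C$ is $BG$. A geometric point of $U_m/N$ is $C$-fixed exactly when the stabilizer of a lift is a complement $C'$ to $N$ in $G$. Thus
$$B^C=\coprod_{C'}\operatorname{colim}_mU_m^{C'}/N=\coprod_{C'}BN.$$
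Let $E_n$ be the Thom spectrum of $-n\lambda$ over $BG$. It is split, and (R3) gives a tower of cofibre sequences
$$(T^{-n\lambda}\wedge B_+)^C\to\Sigma^\infty_+B^C\xrightarrow{\ \partial\ }\Sigma E_n.$$
We must show that $\partial$ induces an equivalence $(\Sigma^\infty_+B^C)^\wedge\to\lim\Sigma E_n^\wedge$. Under the Thom isomorphisms, the transition maps in cohomology are multiplication by $x=y_\lambda$.

*Case 1: $\lambda$ is trivial on all elements of order $p$.* There are no complements, so $B^C$ is empty. Also $\lambda$ is a $p$-th power in the character group, so $x=0$. The maps $H\wedge E_{n+1}\to H\wedge E_n$ are therefore null. By (R5), $\lim E_n^\wedge=0$.

*Case 2: $\lambda$ is nontrivial on some element of order $p$.* Then $G=C\times N$. By (5),
$$\operatorname{colim}\bar H(E_n)=\bar H(BG)[x^{-1}]=\mathcal O(\mathsf X\times\mathsf Z).$$
This identification is $\bar{\mathcal A}$-linear. Indeed, it is linear on $\bar H(BG)$, and on both sides multiplication by $x^{p^l}$ commutes with $\mathcal A(l)$ by the Cartan formula.

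The complements are the graphs of the homomorphisms $\gamma\in\operatorname{Hom}(C,N)=\Gamma$. By naturality for the inclusion $B^C\to B$, the $\gamma$-component of $\partial$ is
$$\Sigma^\infty_+BN\xrightarrow{\partial_n}\Sigma L_n\wedge BN_+\to\Sigma E_n.$$
The last map is induced by the automorphism $(c,w)\mapsto(c,\gamma(c)w)$ of $C\times N$. It sends $y_i$ to $y_i+\gamma_ix$ and $v_i$ to $v_i+\epsilon_i\gamma_iu$.

By Lemma 5.1, this component of $\partial^*$ is $\omega\circ\operatorname{Res}\circ\gamma^*$, where $\omega$ multiplies each bidegree of $M$ by a nonzero scalar. The bijection $\omega$ is $\bar{\mathcal A}$-linear, because $\operatorname{Res}$ is surjective and both $\operatorname{Res}$ and $\omega\operatorname{Res}$ are linear. So $\partial^*$ is a Tor-equivalence by Proposition 3.1. Lemma 4.1, applied with the monomial bases, completes the proof. ∎

**Proposition 5.3.** *The object $\Delta_G=F(\widetilde EG,\mathbb S_G^\wedge)$ is zero.*

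*Proof.* We use induction on $|G|$. The trivial group is clear.

*Claim: $\Delta_G$ pulls back to zero on $[Y/G]$ whenever $Y$ is smooth, a proper subgroup $K$ acts trivially, and $G/K$ acts freely.*

Both $G$ and $G/K$ are diagonalizable. For a local $k$-algebra $R$, Kummer theory gives a natural isomorphism $H^1_{\mathrm{et}}(R,G)=\operatorname{Ext}^1(\widehat G,R^\times)$, where $\widehat G$ is the character group. Hence $H^1_{\mathrm{et}}(R,G)\to H^1_{\mathrm{et}}(R,G/K)$ is surjective. So the $G/K$-torsor $Y\to Y/G$ lifts Zariski locally to a $G$-torsor. The gerbe $[Y/G]$ is therefore locally isomorphic to $U\times[\operatorname{Spec}k/K]$, with $U$ a smooth scheme.

By (R1), the construction of $\Delta$ is intrinsic to the stack and commutes with smooth representable pullback. On these open substacks, $\Delta_G$ is thus the pullback of $\Delta_K=0$. This proves the claim.

Choose a surjection $\lambda:G\to C$. The claim applies to $Y=n\lambda\setminus0$, and it gives $\Delta_G\simeq F(T^{n\lambda},\Delta_G)$ for all $n$. Put $T^{\infty\lambda}=\operatorname{colim}T^{n\lambda}$. We have $T^{\infty\lambda}\wedge EG_+=0$: over a free $G$-scheme, $\lambda$ is locally trivial, so the transition maps are locally null. Consequently,
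$$\Delta_G\simeq F(T^{\infty\lambda}\wedge\widetilde EG,\mathbb S_G^\wedge)\simeq\lim_n(T^{-n\lambda})^\wedge.$$

By Proposition 5.2, $\Delta_G^G=0$ in $\mathrm{SH}(k)$. So the generators in (R2) with $K=G$ admit no nonzero maps to $\Delta_G$. The claim gives the same for all other generators. ∎

**Proof of Theorem B(1).** Let $\Delta$ be the fibre of $\sigma_{G,p}$. It is $(I,p,\eta)$-complete. The augmentation ideal of $A(P)$ is nilpotent modulo $p$, so $\Delta$ restricts to $\Delta_P$.

By Proposition 5.3, $\Delta_P$ vanishes over $k'=k(\mu_p)$. By (2), $\chi(\operatorname{Spec}k')$ acts as zero on $\Delta_P$. This element is $[k':k]$ plus a multiple of $\eta$, and $[k':k]$ is prime to $p$. So $\eta$ acts invertibly on $\Delta_P$, and completeness gives $\Delta_P=0$.

By (2) again, $[G/P]$ acts as zero on $\Delta$. Hence the element $[G:P]-[G/P]\in I$ acts invertibly on $\Delta$. By $I$-completeness, $\Delta=0$. ∎

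## 6. Nonabelian Sylow subgroups

### A universal class

For a vector bundle $V$ of rank $n$ on a smooth scheme $U$, put
$$\theta(V)=n-\chi(\mathbb P(V))\in\operatorname{End}(\mathbb S_U).$$
Traces are functorial for equivalences and for symmetric monoidal functors. So this construction is a map of presheaves of spaces, and it defines
$$\theta:\Sigma^\infty_+BGL_n\to\mathbb S.$$

The image of $\theta$ in $MGL^{0,0}(BGL_n)$ is zero. Indeed, the projective bundle theorem writes $MGL_U\wedge\mathbb P(V)_+$ as a sum of $n$ modules $\Sigma^{2q,q}MGL_U$. Each has Euler characteristic $\langle-1\rangle^q=1$, since $\eta=0$ in $MGL$. So the class vanishes on every finite Grassmannian. The space $BGL_n$ is equivalent to the infinite Grassmannian. Restriction between the finite Grassmannians is surjective in $MGL^{**}$, so there is no $\lim^1$ term.

Thus $\theta$ lifts to $J=\operatorname{fib}(\mathbb S\to MGL)$.

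Write $\deg E\le c$ if $\pi_{a,b}E=0$ whenever $a-2b>c$. This condition is preserved by sums, limits, extensions and the suspensions $\Sigma^{2q,q}$.

**Lemma 6.1.** *If $Q$ is bounded below and $\deg(MGL\wedge Q)\le c$, then*
$$\deg F\big(BGL_{n+},(J^{\wedge l}\wedge Q)^\wedge_\eta\big)\le c-l.$$
*In particular, for $l>c$, every map $\mathbb S\to Q$ sends $\theta^l$ to zero in $[BGL_{n+},Q^\wedge_\eta]$.*

*Proof.* The modules $MGL\wedge MGL$ and $MGL\wedge BGL_{n+}$ are sums of modules $\Sigma^{2q,q}MGL$. The module $MGL\wedge J$ is a sum of modules $\Sigma^{2q-1,q}MGL$. Hence each spectrum
$$F(BGL_{n+},MGL^{\wedge s+1}\wedge J^{\wedge l}\wedge Q)$$
is a product of sums of spectra $\Sigma^{2q-l,q}MGL\wedge Q$, with $q\in\mathbb Z$. The bound follows by totalizing and using (R5). The last assertion holds because $\theta^l$ lifts to $J^{\wedge l}$. ∎

Suppose the base field $L$ contains a primitive $p^m$-th root of unity $\zeta$. Call a map $\tau:\Sigma^{0,-1}\mathbb S/p^m\to\mathbb S/p^m$ a *Bott map* if it induces on $H\mathbb Z/p^m$ multiplication by a generator of $H^{0,1}(L;\mathbb Z/p^m)=\mu_{p^m}$.

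A Bott map exists if $m\ge2$ and $-1$ is a square in $L$. In that case $p^m[\zeta]=[\zeta^{p^m}]=0$ in $K_1^{MW}(L)$, so $[\zeta]$ is the boundary of a class in $\pi_{0,-1}(\mathbb S/p^m)$. This class extends to a self-map, because $p^m$ annihilates $\mathbb S/p^m$. Its effect on $H\mathbb Z/p^m$ is determined by the bottom cell, since $H^{-1,1}(L;\mathbb Z/p^m)=0$. It is therefore multiplication by $\zeta^{\pm1}$.

**Lemma 6.2.** *Let $Q$ be the cofibre of a Bott map over a perfect field $L$. Then $\pi_{0,0}(H\mathbb Z\wedge Q)=\mathbb Z/p^m$, generated by the bottom cell. If $K^M_w(L)/p=0$ for $w>c$, then $\deg(MGL\wedge Q)\le c$.*

*Proof.* By the norm residue theorem [V2], $H^{i,w}(L;\mathbb Z/p^m)$ agrees with étale cohomology for $i\le w$. It vanishes for $i>w$. So the only nonzero homotopy groups of $H\mathbb Z\wedge Q$ are
$$\pi_{-w,-w}=K^M_w(L)/p^m.$$
This proves the first assertion, and it gives $\deg(H\mathbb Z\wedge Q)\le c$.

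By the Hopkins–Morel–Hoyois theorem [Ho2, §8], the $q$-th slice of $MGL_{(p)}$ is a sum of copies of $\Sigma^{2q,q}H\mathbb Z_{(p)}$, and the $q$-th effective cover is $q$-connective. So only finitely many slices contribute to each homotopy group of $MGL\wedge Q$, and the bound follows. ∎

For an $n$-dimensional representation $V$ of $G$, put
$$\theta_V=n-\chi(\mathbb P(V))\in\pi^G_{0,0}\mathbb S_G.$$
By functoriality of traces, its image under the Segal map is the pullback of $\theta$ along $BG\to BGL_n$.

Suppose that $\mu_{\exp G}\subset k$ and that $-1$ is a square, so that $\chi(\mathbb P^{j-1})=j$. The scheme $\mathbb P(V)^P$ is the disjoint union of the projectivized eigenspaces for the characters of $P$. Therefore
$$\varphi_P(\theta_V)=n-\dim V^{[P,P]}.\tag{6}$$
This integer is nonzero if $V$ is faithful and $P$ is nonabelian.

**Proof of Theorem B(2).** Let $V$ be the regular representation, and let $d\neq0$ be the integer in (6). Choose $m\ge2$ with $p^m\nmid d^3$. Let $L$ be obtained from the prime field of $k$ by adjoining $\sqrt{-1}$, $\mu_{p^m}$ and $\mu_{\exp G}$. This is a finite field or a totally imaginary number field, so $K^M_w(L)/p=0$ for $w>2$.

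Let $Q$ be the cofibre of a Bott map modulo $p^m$ over $L$. By Lemmas 6.1 and 6.2, $\theta_V^3$ maps to zero in $[BG_+,Q^\wedge_\eta]$. This remains true over every extension of $L$.

Suppose that $\sigma_{G,p}$ is an equivalence on fixed points over $k$. By (R1), it is also one over every finite extension of $k$, so we may assume $L\subset k$. Smashing with the finite spectrum $Q$, we deduce that
$$\theta_V^3=0\quad\text{in }\pi^G_{0,0}\big((\mathbb S_G)^\wedge_{I,p,\eta}\wedge Q\big).$$
Apply the mark homomorphism (3), followed by $Q^\wedge\to H\mathbb Z\wedge Q$. We get $d^3=0$ in $\mathbb Z/p^m$, a contradiction. ∎

**Proof of Theorem A.** The first condition implies the second. The second implies the third, by $p$-completion and Theorem B(2).

Assume the third, and let $\Delta$ be the fibre of $\sigma_G$. Its underlying spectrum is zero, so $[G]$ acts as zero on $\Delta$ by (2). Since $|G|-[G]\in I$, the object $\Delta$ is $|G|$-complete. By Theorem B(1), $\Delta/p=0$ for every $p$ dividing $|G|$. So $|G|$ acts invertibly on $\Delta$, and $\Delta=0$. ∎

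### Proof of Theorem C

Work over $\mathbb C$. The map
$$\pi_{0,-1}\mathbb S^\wedge_p\to\operatorname{Hom}(\mathbb Z/p^\infty,K_1^{MW}(\mathbb C))$$
is surjective, and $K_1^{MW}(\mathbb C)=\mathbb C^\times$. Choose $\tau$ lifting a compatible system of primitive roots of unity, and put $Q=\mathbb S^\wedge_p/\tau$.

Each $Q/p^m$ is the cofibre of a Bott map, and Lemma 6.2 applies with $c=0$. Apply Lemma 6.1 and take the limit over $m$. This gives
$$\deg F(BGL_{n+},(J\wedge Q)^\wedge)\le-1.$$
So $\theta$ is divisible by $\tau$. Pulling back to $BG$, we obtain for each representation $V$ a class $y$ with
$$\sigma_{G,p}(\theta_V)=\tau y,\qquad y\in\pi_{0,1}F(BG_+,\mathbb S^\wedge).\tag{7}$$

Equivariant Betti realization $\operatorname{Re}$ is a symmetric monoidal left adjoint [HVØ, Appendix A]. It commutes with geometric fixed points, since it does so on smooth $G$-schemes. Its right adjoint preserves complete objects. So on homotopy groups it carries $\sigma_{G,p}$ and $\varphi_P$ to their topological counterparts.

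The topological Segal map is an equivalence [Ca], and we use it to identify its source and target. With $t=\operatorname{Re}\tau\in\mathbb Z_p$, equation (7) gives
$$t\cdot\varphi_P(\operatorname{Re}y)=\varphi_P(\theta_V)\quad\text{in }\mathbb Z_p.\tag{8}$$

*Part 1.* Take $V$ faithful. By (6) and (8), $\varphi_P(\operatorname{Re}y)\ne0$. So every power $y^j\in\pi_{0,j}$ has infinite order. In contrast, the completion of a bounded below spectrum has $\pi_{0,j}=0$ for large $j$, by Morel's theorem and the Milnor sequence.

*Part 2.* Take $V$ to be the irreducible representation of dimension 2, so that $\varphi_G(\theta_V)=2$. Let $\nu\in\pi_{3,2}\mathbb S^\wedge$ be the second Hopf map, whose realization has order 8. We also use that $\pi_{3,3}\mathbb S^\wedge=\mathbb Z/2$, generated by $\eta^3$ [DI, HKO].

Suppose that $y\nu=\sigma_{G,2}(z)$ for some $z$ in bidegree $(3,3)$. By (8),
$$t\cdot\operatorname{Re}\varphi_G(z)=2\operatorname{Re}\nu.$$
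The left side is killed by 2, while the right side has order 4. So $\sigma_{G,2}$ is not surjective on $\pi^G_{3,3}$.

To reach bidegree $(0,0)$, let $k$ have characteristic zero and consider $f:\operatorname{Spec}k(t_1)\to\operatorname{Spec}k$. By continuity and dualizability,
$$f_*\mathbb S_G=\mathbb S_G\wedge\Omega,\qquad\Omega=\operatorname{colim}_UF((U\setminus0)_+,\mathbb S),$$
where $U$ runs over the open neighbourhoods of $0$ in $\mathbb A^1$. The Gysin boundary at 0 and the coordinate function give compatible maps
$$S^{1,1}\to\Sigma^\infty_+(U\setminus0)\to S^{1,1}$$
whose composite is an equivalence. So $S^{-1,-1}$ is a retract of $\Omega$.

The functor $f_*$ commutes with completion and with $F(EG_+,-)$. Hence the Segal map on $\pi^G_{a+1,b+1}$ over $k$ is a retract of the Segal map on $\pi^G_{a,b}$ over $k(t_1)$. Applying this three times shows that $\sigma_{G,2}$ is not surjective on $\pi^G_{0,0}$ over $\mathbb C(t_1,t_2,t_3)$. ∎
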